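# Aligning Many Strings: Subexponential Approximation Schemes with Clustering Applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study multiple sequence alignment with the sum-of-pairs score under a metric scoring scheme. Aligning all the strings to the best one among them gives a 2-approximation. No constant factor below 2 was known, even in time $2^{N^{o(1)}}$ on inputs of size $N$, and it has been open since the 1990s whether the problem is APX-hard.

For every fixed $\epsilon>0$, we give a deterministic $(1+\epsilon)$-approximation algorithm for any number of strings of length at most $m$. It runs in time
$$\exp\big(m^{O(\log\log\log m/\log\log m)}\log^4N\big)=2^{N^{o(1)}}.$$
Hence the problem is not APX-hard unless the Exponential Time Hypothesis fails. The algorithm reconstructs a near-optimal alignment from a small tuple of inputs, an idea that Chakraborty, Das and Krauthgamer [ITCS, 2023] used for permutations. We obtain the same guarantees for median string and center string, and extend them to $k$-median and $k$-center under edit distance, with or without outliers.

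## 1 Introduction

Multiple sequence alignment is a basic task of computational biology. Given $n$ strings of length at most $m$, one inserts gaps so that they become the rows of a matrix with similar letters in the same column. The standard objective is the *sum-of-pairs* (SP) score, which adds up the costs of the pairwise alignments induced by the matrix. (Section 2 has the formal definitions.) We consider *metric* scoring schemes, such as the unit costs of the Levenshtein distance. Two close relatives are the *median string* and *center string* problems. They ask for one string that minimizes the sum, respectively the maximum, of its edit distances to the inputs.

All three problems are NP-hard [WJ94, BD01, Jus01, Eli06, HC00, NR03], and all have a simple 2-approximation based on the best input string. For SP alignment, Gusfield [Gus93] obtained the ratio $2-2/n$ and Pevzner [Pev92] improved it to $2-3/n$. Bafna, Lawler and Pevzner [BLP97] reached $2-l/n$ in time exponential in $l$. A constant improvement over 2 by this method takes time exponential in $n$, as does the exact dynamic program. Approximation schemes are known when the alignment is confined to a narrow band [MWL07] or has few gaps per string [JD04]. To our knowledge, none of the three unrestricted problems had a $(2-\delta)$-approximation, for a constant $\delta>0$, running in time $2^{N^{o(1)}}$ on inputs of size $N$.

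On the hardness side, Just [Jus01] proved that SP alignment is MAX SNP-hard for a certain non-metric scoring matrix. Jiang, Kearney and Li [JKL99] asked whether the metric case has a polynomial-time approximation scheme (PTAS). The standard way to rule one out is to prove APX-hardness, and whether this holds in the metric case has remained open.

More is known for permutations under the Ulam metric, where the output must be a permutation as well. Chakraborty, Das and Krauthgamer broke the factor 2 for the median [CDK21], and then for $k$-median [CDK23]. The second paper shows that a $1.999$-approximate median is either an input or can be reconstructed from five inputs, and it names the edit metric as an open direction. The Ulam median is NP-hard to approximate within some constant factor [ACC+26], so one might expect the same for general strings.

### 1.1 Our Contribution

Our results apply to every metric scoring scheme whose nonzero costs lie within a constant factor of one another. This includes every fixed metric scoring matrix, and also unit costs over alphabets of any size. Throughout, $\Gamma$ denotes a bound of the form
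$$\Gamma=m^{O(\log\log\log m/\log\log m)}=m^{o(1)}.$$

**Theorem 1.1.** *For every fixed $\epsilon>0$, there is a deterministic algorithm that, given any number of strings of length at most $m$, finds a $(1+\epsilon)$-approximate SP alignment in time $\exp(\Gamma\log^4N)$.*

The second result gives a short list that contains a substitute for every possible center.

**Theorem 1.2.** *For every fixed $\epsilon>0$, there is a deterministic algorithm that, given a set $S$ of strings of length at most $m$, computes in time $\exp(\Gamma\log^2N)$ a list $\mathcal C$ with the following property. For every string $y$ there is $y'\in\mathcal C$ such that*
$$\mathrm{ed}(x,y')\le(1+\epsilon)\,\mathrm{ed}(x,y)\qquad\text{for all }x\in S.$$
*In particular, median string and center string can be $(1+\epsilon)$-approximated within this time.*

The list also yields $(1+\epsilon)$-approximations for $k$-median and $k$-center in time $\exp(k\Gamma\log^2N)$ (Section 4.1).

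These algorithms settle the APX-hardness question in the negative, assuming the Exponential Time Hypothesis (ETH). This hypothesis states that 3-SAT on $v$ variables requires time $2^{\Omega(v)}$ [IP01].

**Corollary 1.3.** *Assume ETH, or merely that 3-SAT cannot be solved in time $2^{v^{o(1)}}$. Then none of SP alignment, median string and center string is NP-hard to approximate within a constant factor greater than 1. In particular, none of them is APX-hard or MAX SNP-hard.*

*Proof.* A polynomial-time reduction from 3-SAT produces instances of size $N=v^{O(1)}$, which the theorems approximate in time $2^{v^{o(1)}}$. By the PCP theorem [ALM+98], an APX-hard or MAX SNP-hard problem is NP-hard to approximate within some constant greater than 1. ∎

### 1.2 Technical Overview

The algorithm of [CDK23] tries every small tuple of inputs and reconstructs a solution from it by voting. Its analysis branches on whether the inputs disagree with the optimum in the same places. We keep this plan. The obstacle is that letters repeat, so an input can be aligned to a proposed solution in exponentially many ways. A solution might therefore fit a tuple well and the other inputs badly.

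**Reconstructing an alignment from a sample.** We align a sample exactly and choose a typical row $r$. In columns where few rows disagree with $r$, the triangle inequality through $r$ is almost tight, so $r$ can stand in for the column. The remaining *contested* columns are few. A linear program then places all the inputs while trying to reproduce the sample's votes in those columns. Combining exhaustive sampling with a linear program goes back to [AKK99], and sampling was used for banded alignment in [MWL07].

By duality, the program can fail only if some modification of $r$ at the contested columns fits the sample much better than it fits the whole input. We call such a modification a *template*.

**Few templates are distinguishable.** There are exponentially many templates that modify $r$ in $L$ places. We show that only $\exp(m^{o(1)}\,\mathrm{polylog}\,N)$ of them can be told apart, when the cost of each input $x$ is measured to within $o(L+\mathrm{ed}(x,r))$. A union bound then shows that a small sample is representative.

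To prove this, we spread the modifications evenly over the leaves of a tree. We estimate the cost of any string by reading $m^{o(1)}$ random nodes, chosen independently of that string. At most nodes an optimal alignment stays in a narrow band. Within the band, an online learner can predict the alignment from earlier, coarser estimates. Evaluating a prediction is only an average over the children, which can be sampled.

The closest earlier work for this step is OpenAI's almost-linear-time approximation scheme for the edit distance of two strings [Ope26]. Tables refined over rounds, bands controlled by a telescoping variance, and online prediction inside the bands all appear there. The multiscale straightness of alignments is due to Mao and Rubinstein [MR26], and hierarchical estimation with few queries to one string is due to Andoni, Krauthgamer and Onak [AKO10].

The theorem of [Ope26] bounds the time needed to compare two given strings. We need to bound the information about one template that determines its cost against all the inputs, so we give a separate, complete proof. It uses $r$ to balance the tree and to bound the range of each table. It also uses the optimistic update rule of Steinhardt and Liang [SL14] (see also [RS13]) and multilevel Monte Carlo estimation [Gil08].

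**Listing candidate centers.** We build candidates by concatenating shorter ones, and discard any candidate that is indistinguishable from one already kept. The bound above keeps the lists short. The result is an approximate centroid set in the spirit of [Mat00]. As in [CDK23], one list serves all the clusters at once.

### 1.3 Conclusion

The factor 2 for these three problems can be reduced to $1+\epsilon$ in time $2^{N^{o(1)}}$. Under ETH, this separates the edit metric from the Ulam metric. The results are asymptotic, and the constants are far too large for practical use.

We do not decide whether a PTAS exists. Our theorems show that, under ETH, a reduction from 3-SAT that rules one out must take superpolynomial time. It would be interesting to handle scoring schemes with unbounded cost ratios, or affine gap penalties.

## 2 Preliminaries

**Notations.** Let $\Sigma$ be the alphabet and let $\bar\Sigma=\Sigma\cup\{-\}$, where $-$ is the gap symbol. The scoring scheme is a rational metric $\sigma$ on $\bar\Sigma$. We scale it so that $\kappa\le\sigma(a,b)\le1$ for $a\ne b$, where $\kappa>0$ is a constant. We extend $\sigma$ bilinearly to real vectors indexed by $\bar\Sigma$, and identify a symbol with its point mass.

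The input is a multiset $S=\{x_1,\dots,x_n\}$ of strings of length at most $m$. Since $m$ is only an upper bound, we may assume that it exceeds any constant depending on $\epsilon$ and $\kappa$. Let $N$ be the larger of $n+m+|\bar\Sigma|$ and the encoding length of the input.

Let $M$ be the least perfect square that is at least $(\log_2m)^{1/40}$. Thus $M$ also exceeds any required constant, and in particular $M\ge1/\kappa$.

**Alignments and edit distance.** An *alignment* of $S$ is a matrix $A$ over $\bar\Sigma$ whose $i$-th row spells $x_i$ once its gaps are removed. Its SP cost is $\sum_{i<j}\sum_c\sigma(A_{ic},A_{jc})$. The *normalized cost* of an alignment with $n$ rows is $2/n^2$ times its SP cost. It equals $\sum_c\sigma(q_c,q_c)$, where $q_c$ is the distribution of symbols in column $c$. Dynamic programming finds an optimal alignment of $s$ strings in time $(2m+2)^s\,\mathrm{poly}(s,N)$.

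The edit distance $\mathrm{ed}(x,y)$ is the optimal cost for two strings. It is a metric, it is at least $\kappa$ on distinct strings, and
$$\kappa\,\big||x|-|y|\big|\le\mathrm{ed}(x,y)\le\max\{|x|,|y|\}.$$
The $k$-median and $k$-center problems ask for $k$ strings in $\Sigma^*$ that minimize the sum, respectively the maximum, over $x\in S$ of the distance from $x$ to the nearest chosen string.

**Templates.** A *template* $y$ over a string $r$ is a sequence of columns. Column $c$ has a *base symbol* $\rho_c\in\bar\Sigma$ and a *perturbation* $g_c:\bar\Sigma\to[-1,1]$. The base symbols spell $r$ once gaps are removed. A column is *marked* if $g_c\ne0$.

A *placement* of a string $x$ assigns some of its letters, in order, to distinct columns. The other letters are *private*. Let $b_c$ be the letter assigned to column $c$, or a gap if there is none. The *base cost* of the placement is
$$\sum_c\sigma(\rho_c,b_c)+\sum_{a\text{ private}}\sigma(a,-),$$
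and its *cost* is the base cost plus $\sum_cg_c(b_c)$. Let $F_y(x)$ be the minimum cost of a placement. The minimum base cost is $\mathrm{ed}(x,r)$. An unmarked column with base symbol $-$ has no effect on $F_y$, and we delete such columns whenever we count or encode templates.

**Lemma 2.1.** *Let $y$ be a template over $r$ with at most $w$ marked columns.*

1. *$|F_y(x)-\mathrm{ed}(x,r)|\le w$.*
2. *Adding or removing a letter at either end of $x$ changes $F_y(x)$ by at most 3.*
3. *If $y$ is a concatenation $y_1\cdots y_B$, then $F_y(x)$ is the minimum of $\sum_jF_{y_j}(x^{(j)})$ over all decompositions $x=x^{(1)}\cdots x^{(B)}$.*

*Proof.* The perturbations change the cost of any placement by at most $w$, which gives Item 1. For Item 2, a new letter can be made private at cost at most 1, and replacing a placed letter by a gap adds at most $1+2$. For Item 3, placements can be cut and concatenated at column boundaries. ∎

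A *profile template* is one in which $g_c=\sigma(\lambda_c,\cdot)-\sigma(\rho_c,\cdot)$ for distributions $\lambda_c$ on $\bar\Sigma$. In particular, an alignment of $r$ with a string $y$ gives a profile template, by taking $\lambda_c$ to be the symbol in the row of $y$. Its marked columns are those holding two different symbols, and its cost function is $\mathrm{ed}(\cdot,y)$.

**Definition 1.** Given $r$, an integer $L$ and a set $X$ of strings, two templates $y,y'$ over $r$ are *separated* if some $x\in X$ satisfies
$$|F_y(x)-F_{y'}(x)|>\frac{L+\mathrm{ed}(x,r)}M.$$

Both algorithms rely on the following bound, which is proved in Section 5.

**Theorem 2.2 (Packing bound).** *Let $|r|\le m$ and $1\le L\le4mM$. Let $X$ be a finite nonempty set of strings, and let $\mathcal G$ be a finite set of perturbations containing $0$. Let $\mathcal Y$ be a family of pairwise separated templates over $r$, each with at most $L$ marked columns and with all perturbations in $\mathcal G$. Then*
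$$\ln|\mathcal Y|\le\Gamma_0\log(2|X|)\log(2|\mathcal G|),$$
*where $\Gamma_0=m^{O(\log\log\log m/\log\log m)}$.*

## 3 Approximation Algorithm for Multiple Alignment

In this section we prove Theorem 1.1.

**Description of the algorithm.** Set $s=\lceil CM^4\Gamma_0\log^3N\rceil$ for a large absolute constant $C$. The algorithm runs the procedure Extend on every tuple $R\in S^s$, and returns the cheapest alignment found.

The procedure starts from an alignment of $R$, with column distributions $q_c$, a distinguished row $(\rho_c)$, and a set $D$ of columns. A *fractional placement* $\mathbf P$ gives each input a probability distribution over its placements into the columns of this alignment. Draw a uniformly random input and then a placement for it. Let $p_c$ be the distribution of the symbol in column $c$, and let $\iota$ be the expected cost of the private letters. Define
$$\Psi(\mathbf P)=2\iota+\sum_{c\notin D}2\sigma(\rho_c,p_c)+\sum_{c\in D}\Big(\sigma(q_c,q_c)+2\max_{a\in\bar\Sigma}\sigma(a,p_c-q_c)\Big).$$

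> **Procedure 1: Extend$(R)$**
>
> 1. Compute an optimal alignment of $R$ with no all-gap column. Let $q_c$ be its column distributions and let $\nu=\sum_c\sigma(q_c,q_c)$.
> 2. Choose a row $(\rho_c)$ with $\sum_c\sigma(\rho_c,q_c)\le\nu$. Let $r$ be the string it spells.
> 3. Let $D=\{c:\sigma(\rho_c,q_c)>1/\sqrt M\}$ be the set of contested columns.
> 4. Find a fractional placement $\mathbf P$ that minimizes $\Psi$.
> 5. Round $\mathbf P$ to an alignment of $S$ by Lemma 3.1, and return it.

The row in Step 2 exists because the average of that sum over the rows is $\nu$. Consequently, $|D|\le\nu\sqrt M$.

**Running time analysis.** The placements of one string are the source-to-sink paths of the usual alignment grid. A fractional placement is therefore given by one unit flow per input, and $p_c$ and $\iota$ are linear in these flows. So Step 4 is a linear program of size $\mathrm{poly}(s,N)$. Each flow decomposes into polynomially many paths, and Step 5 takes polynomial time as well. The total time is
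$$n^s(2m+2)^s\,\mathrm{poly}(s,N)\le\exp(\Gamma\log^4N).$$

**Analyzing the approximation factor.** We first show that $\Psi$ bounds the cost of an actual alignment.

**Lemma 3.1.** *Given $\mathbf P$, one can deterministically construct in polynomial time an alignment of $S$ with normalized cost at most $\Psi(\mathbf P)$.*

*Proof.* Draw the placements independently. Give each private letter a new column, at a position consistent with its row. This produces an alignment. Its expected normalized cost is at most $2\iota+\sum_c\sigma(p_c,p_c)$, since this expression also counts the nonnegative cost of two independent placements of the same input.

For $c\notin D$, the triangle inequality gives $\sigma(p_c,p_c)\le2\sigma(\rho_c,p_c)$. For $c\in D$,
$$\sigma(p_c,p_c)-\sigma(q_c,q_c)=\sigma(p_c+q_c,\,p_c-q_c)\le2\max_a\sigma(a,p_c-q_c).$$
Hence the expectation is at most $\Psi(\mathbf P)$. The cost is a sum over pairs of rows, so the method of conditional expectations applies. ∎

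For a function $f$ on strings, let $\Delta_R(f)$ be its average over $S$ minus its average over $R$. For a family $\lambda=(\lambda_c)_{c\in D}$ of distributions on $\bar\Sigma$, let $y(\lambda)$ be the profile template over $r$ with base symbols $\rho_c$ that uses $\lambda_c$ on $D$ and is unmarked elsewhere.

**Lemma 3.2.** *For every tuple $R$,*
$$\min_{\mathbf P}\Psi(\mathbf P)\le\Big(1+\frac2{\kappa\sqrt M}\Big)\nu+2\max_\lambda\Delta_R(F_{y(\lambda)}).$$

*Proof.* Define $\Psi(\mathbf P,\lambda)$ by replacing each maximum in $\Psi$ with $\sigma(\lambda_c,p_c-q_c)$. This function is affine in each argument, both arguments range over polytopes, and $\Psi(\mathbf P)=\max_\lambda\Psi(\mathbf P,\lambda)$. By the minimax theorem, it suffices to bound $\min_{\mathbf P}\Psi(\mathbf P,\lambda)$ for each $\lambda$.

For fixed $\lambda$, the inputs can be optimized separately, so
$$\min_{\mathbf P}\Psi(\mathbf P,\lambda)=\frac2n\sum_{x\in S}F_{y(\lambda)}(x)+\sum_{c\in D}\big(\sigma(q_c,q_c)-2\sigma(\lambda_c,q_c)\big).$$
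The rows of the alignment of $R$ are placements without private letters. Therefore
$$\frac1s\sum_{x\in R}F_{y(\lambda)}(x)\le\sum_{c\notin D}\sigma(\rho_c,q_c)+\sum_{c\in D}\sigma(\lambda_c,q_c).$$
Combining the two displays gives
$$\min_{\mathbf P}\Psi(\mathbf P,\lambda)\le2\Delta_R(F_{y(\lambda)})+\sum_{c\notin D}2\sigma(\rho_c,q_c)+\sum_{c\in D}\sigma(q_c,q_c).$$

For $c\notin D$ we have $1-q_c(\rho_c)\le\sigma(\rho_c,q_c)/\kappa\le1/(\kappa\sqrt M)$. Counting only the pairs in which exactly one symbol is $\rho_c$,
$$\sigma(q_c,q_c)\ge2q_c(\rho_c)\,\sigma(\rho_c,q_c)\ge2\sigma(\rho_c,q_c)-\frac2{\kappa\sqrt M}\,\sigma(\rho_c,q_c).$$
Summing over $c\notin D$ and using $\sum_c\sigma(\rho_c,q_c)\le\nu$ proves the lemma. ∎

Let $\mu$ be the optimal normalized cost of $S$. Let $r_0\in S$ minimize the average distance to $S$, and put $e(x)=\mathrm{ed}(x,r_0)$. Write $e_S$ and $e_R$ for the averages of $e$ over $S$ and over $R$. The average edit distance over all $n^2$ ordered pairs of inputs is at most $\mu$, so $e_S\le\mu$.

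Call $R$ *representative* if
$$\Delta_R(F_y-e)\le\frac{7L+e_S+e_R}M\tag{1}$$
holds for every $r\in S$, every integer $L$ with $\mathrm{ed}(r,r_0)\le L\le4mM$, and every profile template $y$ over $r$ with at most $L$ marked columns.

**Lemma 3.3.** *A uniformly random $R\in S^s$ is representative with probability at least $1-1/(nM)$.*

*Proof.* If $L=0$, then $F_y=e$ and (1) is trivial. So fix $r$ and $L\ge1$.

By Hoeffding's inequality, for every distribution $\lambda$ on $\bar\Sigma$ there is an empirical distribution $\lambda'$ of $\lceil M^2\ln(4|\bar\Sigma|)\rceil$ symbols with $|\sigma(\lambda-\lambda',b)|\le1/M$ for all $b$. Let $\mathcal G$ consist of all functions $\sigma(\lambda',\cdot)-\sigma(\rho,\cdot)$, where $\lambda'$ is an empirical distribution of that many symbols and $\rho\in\bar\Sigma$. Then $\log|\mathcal G|=O(M^2\log^2N)$. Rounding the marked columns of $y$ into $\mathcal G$ changes $F_y$ by at most $L/M$.

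Take $X=S$. Let $\mathcal Y$ be a maximal family of pairwise separated templates over $r$ that have at most $L$ marked columns and perturbations in $\mathcal G$. By Theorem 2.2, $\ln|\mathcal Y|=O(\Gamma_0M^2\log^3N)$. By maximality, every $y$ under consideration has some $y'\in\mathcal Y$ with
$$|F_y(x)-F_{y'}(x)|\le\frac{2L+\mathrm{ed}(x,r)}M\le\frac{3L+e(x)}M\qquad\text{for all }x\in S.\tag{2}$$

By Lemma 2.1 and the triangle inequality, $|F_{y'}-e|\le2L$. Hoeffding's inequality then gives
$$\Pr\big[\Delta_R(F_{y'}-e)>L/M\big]\le\exp\big(-s/(8M^2)\big).$$
By the choice of $s$, the union of these events over all $r$, $L$ and $y'$ has probability at most $1/(nM)$. Outside this union, averaging (2) over $S$ and over $R$ gives (1). ∎

*Proof of Theorem 1.1.* Let $R$ be representative, and let $r,D,\nu$ be as in Extend$(R)$. The average distance from $r$ to the strings of $R$ is at most $\nu$, so $\mathrm{ed}(r,r_0)\le\nu+e_R$.

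Put $L=|D|+\lceil\mathrm{ed}(r,r_0)\rceil$. A nonzero distance is at least $\kappa$, and hence
$$L\le\nu\sqrt M+2(\nu+e_R)/\kappa.$$
Also $L\le4mM$, because $\nu\le2m$ and $\mathrm{ed}(r,r_0)\le m$. So (1) applies to every $y(\lambda)$. By Lemmas 3.1 and 3.2, the output of Extend$(R)$ has normalized cost at most
$$Z(R):=\nu+2(e_S-e_R)+\gamma(\nu+e_S+e_R),\qquad\text{where }\gamma=\frac{50}{\kappa\sqrt M}.$$

Now let $R$ be uniformly random. Restricting an optimal alignment of $S$ to the sampled rows shows that $\mathbb E\,\nu\le\mu$. Also $\mathbb E\,e_R=e_S\le\mu$. Thus $\mathbb E\,Z\le(1+3\gamma)\mu$.

Every tuple satisfies $Z\ge-2e_R\ge-2n\mu$. So by Lemma 3.3, the non-representative tuples contribute at least $-2\mu/M$ to $\mathbb E\,Z$. It follows that some representative tuple has
$$Z(R)\le\frac{1+3\gamma+2/M}{1-1/M}\,\mu\le(1+\epsilon)\mu.$$
The algorithm tries this tuple. ∎

## 4 Approximation Algorithm for Median and Center

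In this section we prove Theorem 1.2.

**Description of the algorithm.** Let $X$ be the set of all substrings of the inputs, including the empty string. For $r\in X$, let $\mathrm{Ball}(r,L)$ be the set of strings having an alignment with $r$ in which at most $L$ columns hold different symbols. We view each such string as a template over $r$. Set
$$L_{\max}=\lfloor m/\kappa\rfloor,\qquad B=\big\lceil L_{\max}^{1/\sqrt M}\big\rceil.$$
We compute a list $\mathcal C_d(r,L)\subseteq\mathrm{Ball}(r,L)$ for all $0\le d\le\sqrt M$, all $r\in X$, and all integers $0\le L\le\min\{B^d,L_{\max}\}$.

> **Procedure 2: Candidates$(S)$**
>
> 1. Set $\mathcal C_0(r,L)=\mathrm{Ball}(r,L)$ for $L\in\{0,1\}$.
> 2. For $d=1,\dots,\sqrt M$, and for each $r$ and $L$:
>    - Consider all decompositions $r=r_1\cdots r_B$ and $L=L_1+\dots+L_B$ with $0\le L_j\le B^{d-1}$. Form all concatenations $y_1\cdots y_B$ with $y_j\in\mathcal C_{d-1}(r_j,L_j)$.
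>    - Greedily choose a maximal subset of these strings that is pairwise separated with respect to $r,L,X$. Call it $\mathcal C_d(r,L)$.
> 3. Return the union $\mathcal C$ of $S$ and all the lists $\mathcal C_{\sqrt M}(r,L)$ with $r\in S$.

**Running time analysis.** Lists with $d=0$ or $L=0$ have polynomial size. For the other lists, Theorem 2.2 applies with $|X|\le n(m+1)^2$ and $|\mathcal G|\le|\bar\Sigma|^2$. So every list has size $\exp(O(\Gamma_0\log^2N))$.

There are at most $((m+1)(L_{\max}+1))^B$ decompositions in Step 2, and separation can be tested in polynomial time. The total time is therefore $\exp(O(B\Gamma_0\log^2N))$. Since $B=\exp(O(\log^{79/80}m))$, this is at most $\exp(\Gamma\log^2N)$.

**Analyzing the approximation factor.**

**Claim 4.1.** *For every $y\in\mathrm{Ball}(r,L)$ there is $y'\in\mathcal C_d(r,L)$ such that, for all $x\in X$,*
$$\mathrm{ed}(x,y')+2L\le(1+1/M)^d\big(\mathrm{ed}(x,y)+2L\big).$$

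*Proof.* For $d=0$ take $y'=y$. For $d\ge1$, write $L=\sum_jL_j$ with $L_j\le B^{d-1}$. Cut the alignment of $r$ and $y$ into $B$ pieces so that $y_j\in\mathrm{Ball}(r_j,L_j)$. Let $y'_j$ be the substitute for $y_j$ given by induction, and put $z=y'_1\cdots y'_B$.

Given $x\in X$, decompose it so that $\mathrm{ed}(x,y)=\sum_j\mathrm{ed}(x^{(j)},y_j)$. All the pieces belong to $X$. Summing the inductive bounds gives
$$\mathrm{ed}(x,z)+2L\le(1+1/M)^{d-1}\big(\mathrm{ed}(x,y)+2L\big).$$
By maximality, some $y'\in\mathcal C_d(r,L)$ is not separated from $z$. Since $\mathrm{ed}(r,z)\le L$,
$$\mathrm{ed}(x,y')\le\mathrm{ed}(x,z)+\frac{L+\mathrm{ed}(x,r)}M\le\mathrm{ed}(x,z)+\frac{\mathrm{ed}(x,z)+2L}M.$$
The two displays give the claim. ∎

*Proof of Theorem 1.2.* Given $y$, let $r\in S$ be an input nearest to it. If $\mathrm{ed}(r,y)\ge m$, then $\mathrm{ed}(x,r)\le m\le\mathrm{ed}(x,y)$ for all $x\in S$, and we take $y'=r$.

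Otherwise, let $L$ be the number of columns holding different symbols in an optimal alignment of $r$ and $y$. Then $L\le L_{\max}$, and $L\le\mathrm{ed}(r,y)/\kappa\le\mathrm{ed}(x,y)/\kappa$ for every $x\in S$. Since $(1+1/M)^{\sqrt M}\le1+2/\sqrt M$, Claim 4.1 gives $y'\in\mathcal C$ with
$$\mathrm{ed}(x,y')\le\Big(1+\frac6{\kappa\sqrt M}\Big)\mathrm{ed}(x,y)\le(1+\epsilon)\,\mathrm{ed}(x,y).$$
For median or center string, return the best member of $\mathcal C$. ∎

### 4.1 Extension to $k$-clustering with outliers

In the variants with outliers, a prescribed number of inputs may be discarded before the objective is evaluated.

**Theorem 4.2.** *For every fixed $\epsilon>0$, the $k$-median and $k$-center problems under edit distance, with or without outliers, can be $(1+\epsilon)$-approximated deterministically in time $\exp(k\Gamma\log^2N)$.*

*Proof.* Try every $k$-tuple from $\mathcal C$, discarding the farthest inputs if outliers are allowed. One of these tuples consists of substitutes for the optimal centers. It increases the distance of each input to its nearest center by a factor of at most $1+\epsilon$. ∎

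## 5 Packing Bound for Templates

It remains to prove Theorem 2.2. We first define deterministic tables that approximate $F_y(x)$. We then show that they can be estimated from a small random part of $y$. The constructions in this section are used only in the analysis.

**The tree.** Let $H=\lceil\log_ML\rceil$ and $W=M^H$. Then
$$L\le W\le ML,\qquad H\le\log_Mm+3\le M^{40}.$$
For each $y\in\mathcal Y$, fix a partition of its columns into $W$ consecutive, possibly empty blocks, each with at most one marked column. Assign the blocks to the leaves of a complete $M$-ary tree of height $H$. A node $v$ of height $h$ then carries a template $y_v$ over a substring $r_v$ of $r$. This template has at most $w_v:=M^h$ marked columns.

The *label* of $v$ records the endpoints of $r_v$ in $r$. For an internal node it also records these endpoints for every child. For a leaf it also records the position and perturbation of the marked column, if there is one, and whether its base symbol is a gap. Thus a leaf's label determines its template. Each label has $O(M\log m+\log|\mathcal G|)$ bits.

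Fix a string $x$. A *state* is a pair $I=(a,b)$ of integers with $0\le a\le b\le|x|$. It stands for the substring $x_I$ at positions $a+1,\dots,b$. Put $\|I-I'\|=|a-a'|+|b-b'|$, and define
$$F_v(I)=F_{y_v}(x_I),\qquad E_v(I)=\mathrm{ed}(x_I,r_v).$$
One can pass from $I$ to $I'$ in $\|I-I'\|$ single-letter steps, by first extending and then shrinking. So $E_v$ is 1-Lipschitz. By Lemma 2.1, $F_v$ is 3-Lipschitz and $|F_v-E_v|\le w_v$.

**Splits and bands.** Let $v$ have children $u_1,\dots,u_M$. A *split* of $I=(a,b)$ is a sequence $P$ of integers $a=a_0\le\dots\le a_M=b$. Its *pieces* are the states $P_j=(a_{j-1},a_j)$, and its *offsets* are
$$o_j=a_j-a-|r_{u_1}\cdots r_{u_j}|.$$
The *grid* of $v$ consists of the multiples of the integer $\max\{1,M^{-44}w_v\}$. Rounding an integer down to this grid decreases it by at most $M^{-44}w_v$. A *grid state* has both endpoints on the grid.

For a grid state $I$, let $\mathcal P(I)$ be the set of its splits with $a_j$ on the grid and $|o_j|\le M^5w_v$ for all $j$. Each $a_j$ has at most $2M^{49}+1$ possible values, so $|\mathcal P(I)|\le\exp(M^2)$. The *band* $\mathcal B(I)$ consists of the splits in $\mathcal P(I)$ that satisfy
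$$\big|o_j-\tfrac jM\,o_M\big|\le M^{-12}w_v\qquad\text{for all }j.$$

**Description of the tables.** Set $T=M^{39}$ and $\eta=M^6$. We define functions $V^t_v$ on all states, for $0\le t\le T$, by induction on the height. At a leaf, $V^t_v=F_v$.

Let $v$ be internal and let $I$ be a grid state. For $P\in\mathcal P(I)$, put
$$Q^t(P)=\sum_{j=1}^MV^t_{u_j}(P_j).$$
If the band is nonempty, let $P^\circ$ be its lexicographically first split. For $P\in\mathcal B(I)$, put
$$\ell_t(P)=\frac{Q^t(P)-Q^t(P^\circ)}{w_v},\qquad d_t(P)=\ell_t(P)-\ell_{t-1}(P).$$
For $t\ge1$, define a probability distribution on the band by
$$\pi^t(P)\ \propto\ \exp\Big(-\eta\,\ell_{t-1}(P)-\sum_{\tau=1}^{t-1}\big(\eta\,\ell_\tau(P)+\eta^2d_\tau(P)^2\big)\Big).\tag{3}$$
This distribution depends only on child tables of index less than $t$. For $t\ge1$, let
$$U^t_v(I)=\min\Big\{\min_{P\in\mathcal P(I)}Q^{t-1}(P),\ \sum_{P\in\mathcal B(I)}\pi^t(P)\,Q^t(P)\Big\},\tag{4}$$
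where a term is read as $+\infty$ if its set of splits is empty. Finally, for every state $I$ and every $t\ge0$, let
$$V^t_v(I)=\min\Big\{E_v(I)+w_v,\ \min_{\substack{1\le\tau\le t\\ I'\text{ a grid state}}}\big(U^\tau_v(I')+3\|I-I'\|\big)\Big\}.\tag{5}$$

**Analyzing the tables.**

**Lemma 5.1.** *The following hold.*

1. *$V^t_v$ is 3-Lipschitz and nonincreasing in $t$, and $F_v\le V^t_v\le E_v+w_v\le F_v+2w_v$.*
2. *$Q^t(P)$ is nonincreasing in $t$, and $Q^0(P)-Q^T(P)\le2w_v$.*
3. *Any two splits $P,P'$ in one band satisfy $|Q^t(P)-Q^t(P')|\le12M^{-11}w_v$.*
4. *In (5) it suffices to consider pairs $(\tau,I')$ with $\|I-I'\|\le w_v$. There are at most $M^{128}$ such pairs.*

*Proof.* In Item 1, only $F_v\le V^t_v$ needs an argument. By induction and Lemma 2.1, every split $P$ of $I'$ has $Q^t(P)\ge F_v(I')$. Hence $U^\tau_v\ge F_v$, and the bound follows because $F_v$ is 3-Lipschitz. Item 2 follows by summing Item 1 over the children.

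For Item 3, all the splits of a state have the same $o_M$. So corresponding cut points of $P$ and $P'$ differ by at most $2M^{-12}w_v$. Each of the $M$ child values then differs by at most $12M^{-12}w_v$.

For Item 4, if $\|I-I'\|>w_v$, then
$$U^\tau_v(I')+3\|I-I'\|\ge E_v(I)-w_v+2\|I-I'\|>E_v(I)+w_v.$$
At most $T(2M^{44}+1)^2\le M^{128}$ pairs remain. ∎

The next claim applies the regret bound of [SL14], whose short proof we include.

**Claim 5.2.** *For $P\in\mathcal P(I)$, the sum $\sum_{t=1}^T\big(U^t_v(I)-Q^t(P)\big)$ is at most $2w_v$. If $P\in\mathcal B(I)$, it is at most $2M^{-4}w_v$.*

*Proof.* The first bound follows by telescoping, since $U^t_v(I)\le Q^{t-1}(P)$.

Now let $P$ be in the band. By Lemma 5.1, every split in the band satisfies $|d_t|\le24M^{-11}$ and $\sum_t|d_t|\le4$. Hence $\sum_td_t^2\le96M^{-11}$ and $\eta|d_t|\le1/2$. Put
$$\Phi_t=\sum_{P'\in\mathcal B(I)}\exp\Big(-\sum_{\tau=1}^t\big(\eta\,\ell_\tau(P')+\eta^2d_\tau(P')^2\big)\Big).$$
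Let $Y_t$ be the normalizing sum in (3), and let $\mathbb E_t$ denote expectation under $\pi^t$. The inequality $\exp(-z-z^2)\le1-z$ for $|z|\le1/2$ gives
$$\Phi_t=Y_t\,\mathbb E_t\exp(-\eta d_t-\eta^2d_t^2)\le Y_t\exp(-\eta\,\mathbb E_td_t).$$
Jensen's inequality gives
$$\Phi_{t-1}=Y_t\,\mathbb E_t\exp(\eta\ell_{t-1})\ge Y_t\exp(\eta\,\mathbb E_t\ell_{t-1}).$$
So $\Phi_t\le\Phi_{t-1}\exp(-\eta\,\mathbb E_t\ell_t)$. We have $\ln\Phi_0\le M^2$, and $\Phi_T$ is at least its term for $P$. Therefore
$$\sum_{t=1}^T\big(\mathbb E_t\ell_t-\ell_t(P)\big)\le\frac{M^2}\eta+\eta\sum_{t=1}^Td_t(P)^2\le M^{-4}+96M^{-5}\le2M^{-4}.$$
By (4), $U^t_v(I)-Q^t(P)\le w_v\big(\mathbb E_t\ell_t-\ell_t(P)\big)$, which finishes the proof. ∎

**Lemma 5.3.** *At the root, with $I=(0,|x|)$,*
$$0\le V^T_{\mathrm{root}}(I)-F_y(x)\le\frac{2\,\mathrm{ed}(x,r)+19W}{M^3}.$$

*Proof.* The lower bound is in Lemma 5.1. For the upper bound, start from the root and choose an optimal split at each node, as in Lemma 2.1. This gives states $I_v$ with $F_v(I_v)=\sum_uF_u(I_u)$. Here and below, $u$ ranges over the children of $v$.

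Choose an optimal placement at each leaf, and let $\beta_v$ be the total base cost of the leaves under $v$. Then
$$\beta_{\mathrm{root}}\le F_y(x)+W\le\mathrm{ed}(x,r)+2W,\qquad\big||x_{I_v}|-|r_v|\big|\le\beta_v/\kappa\le M\beta_v.\tag{6}$$
Define
$$\mathrm{err}_v=\frac1T\sum_{t=1}^TV^t_v(I_v)-F_v(I_v).$$
By monotonicity in $t$, it suffices to bound $\mathrm{err}_{\mathrm{root}}$.

Call an internal node *live* if it and all its ancestors satisfy $\beta_v\le M^3w_v$. Call a node *terminal* if it is not live and is either the root or the child of a live node. The subtrees of the terminal nodes partition the leaves. The total weight $\sum w_v$ of the live nodes is at most $HW\le M^{40}W$.

*Terminal nodes.* A terminal leaf has error zero. Any other terminal node has $\mathrm{err}_v\le2w_v\le2\beta_v/M^3$. So the terminal errors sum to at most $2\beta_{\mathrm{root}}/M^3$.

*Live nodes.* Let $v$ be live. Round $I_v$ and its chosen split down to the grid of $v$, obtaining $\tilde I$ and $\tilde P$. By (6), the original offsets have absolute value at most $M\beta_v\le M^4w_v$. Rounding changes each of them by at most $M^{-44}w_v$, so $\tilde P\in\mathcal P(\tilde I)$. By (5) and the Lipschitz property,
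$$V^t_v(I_v)\le U^t_v(\tilde I)+6M^{-44}w_v,\qquad Q^t(\tilde P)\le\sum_uV^t_u(I_u)+6M^{-43}w_v.$$
Call $v$ *rough* if $\tilde P\notin\mathcal B(\tilde I)$. Claim 5.2 gives
$$\mathrm{err}_v\le\sum_u\mathrm{err}_u+12M^{-43}w_v+\frac{2w_v}T\big(M^{-4}+\mathbf 1[v\text{ is rough}]\big).\tag{7}$$

*The weight of the rough nodes.* Put $z_v=(|x_{I_v}|-|r_v|)/w_v$. Then $z_v$ is the average of $z_u$ over the children, and so
$$\mathrm{Var}_v:=\sum_uw_u(z_u-z_v)^2=\sum_uw_uz_u^2-w_vz_v^2.$$
By (6), each child of a live node has $|z_u|\le M^5$. Telescoping therefore gives
$$\sum_{v\text{ live}}\mathrm{Var}_v\le M^{10}W.$$
If $v$ is rough, then for some $j$ the offsets before rounding satisfy
$$\tfrac12M^{-12}w_v\le\big|o_j-\tfrac jM\,o_M\big|=\Big|\sum_{i\le j}w_{u_i}(z_{u_i}-z_v)\Big|\le\sqrt{w_v\,\mathrm{Var}_v},$$
where the last step is Cauchy–Schwarz. Thus $w_v\le4M^{24}\,\mathrm{Var}_v$, and the rough nodes have total weight at most $4M^{34}W$.

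Summing (7) over the live nodes and using $T=M^{39}$, we get
$$\mathrm{err}_{\mathrm{root}}\le\frac{2\,\mathrm{ed}(x,r)+4W}{M^3}+\frac{12W}{M^3}+\frac{2W}{M^3}+\frac{8W}{M^5}.$$
This is at most the claimed bound. ∎

**Estimating the tables.** Normalize the tables as
$$A^t_v=(V^t_v-E_v)/w_v\in[-1,1].$$
Let $p=\lceil\log_2M\rceil$, and write $\|Z\|_p=(\mathbb E|Z|^p)^{1/p}$ for a random variable $Z$.

A *$(t,\alpha)$-estimator* for $v$ reads the labels of a set of nodes in the subtree of $v$. **This set is determined by its random bits alone.** From those labels, the random bits, $r$ and $x$, it computes numbers $\hat A^\tau_v(I)$ for all $\tau\le t$ and all states $I$. We require that
$$\|\hat A^\tau_v(I)-A^\tau_v(I)\|_p\le\alpha\qquad\text{for every }y,\ x,\ \tau\le t\text{ and }I.$$
Its *cost* is the maximum number of labels read. We always clip the estimates to $[-1,1]$, which cannot increase an error.

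**Lemma 5.4.** *There is an absolute constant $C$ such that, for $0\le t\le T$ and $0<\alpha\le1$, every node of height $h$ has a $(t,\alpha)$-estimator of cost at most $K(h,t)\,\alpha^{-4}$, where $K(h,t)=(Cp)^hM^{Ct}$.*

*Proof.* We use induction on $h$. At a leaf, one label determines the tables. At an internal node, $A^0_v=1$. So let $h,t\ge1$.

Read the label of $v$. Together with $r$ and $x$, it determines $E_v$, the functions $E_u$ of the children, and all the sets $\mathcal P(I)$ and $\mathcal B(I)$.

Put $\alpha'=2^{-128}\alpha$. It suffices to estimate each finite value $U^\tau_v(I)$, for $1\le\tau\le t$, with error at most $\alpha'w_v$ in $\|\cdot\|_p$. Indeed, substitute these estimates into (5), restricted as in Item 4 of Lemma 5.1. The resulting error is at most the maximum of $M^{128}$ such errors, so its norm is at most $M^{128/p}\alpha'w_v\le\alpha w_v$.

The two steps below are run once, and the labels they read serve all states. For the analysis, fix a grid state $I$ with $\mathcal P(I)\ne\emptyset$. If its band is empty, only the first term of (4) needs to be estimated.

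**Step 1 (Earlier indices).** Run a $(t-1,\,M^{-200}\alpha')$-estimator on every child. Consider the entries $A^\tau_{u_j}(P_j)$ with $\tau<t$, $1\le j\le M$ and $P\in\mathcal P(I)$. There are at most $TM(2M^{49}+1)^2\le M^{139}$ distinct such entries. So the largest error $\zeta$ among them satisfies $\|\zeta\|_p\le M^{-61}\alpha'$.

We obtain every $Q^\tau(P)$ with $\tau<t$ to within $\zeta w_v$. On the band, this gives $\ell_\tau$ to within $2\zeta$ and $d_\tau$ to within $4\zeta$. The terms $E_u$ cancel in $d_\tau$, so both its true and its estimated value lie in $[-4,4]$. Hence the error in $d_\tau^2$ is at most $32\zeta$.

For $\tau\le t$, compute $\hat\pi^\tau$ by substituting these estimates into (3). Each exponent changes by at most $34\eta^2T\zeta$. Changing every exponent by at most $\delta$ moves the normalized distribution by at most $2\delta$ in $\ell_1$ distance, as one sees by differentiating along the segment between the two exponent vectors. Also, $Q^\tau$ varies by at most $w_v$ over the band. Therefore
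$$\Big|\sum_P\big(\hat\pi^\tau(P)-\pi^\tau(P)\big)\,Q^\tau(P)\Big|\le68M^{51}\zeta w_v.$$

Consequently, for every index up to $t$, using the estimated distributions and the estimates of $Q^0,\dots,Q^{t-1}$ in (4) causes an error of at most $M^{52}\zeta w_v$. This has norm at most $\alpha'w_v/2$. The only quantity still missing is $\sum_P\hat\pi^t(P)Q^t(P)$. It equals a known combination of the values $E_u$, plus $w_v\bar Z$, where
$$\bar Z=\frac1M\sum_{j=1}^MZ_j,\qquad Z_j=\sum_P\hat\pi^t(P)\,A^t_{u_j}(P_j).$$

**Step 2 (The current index).** We estimate $\bar Z$ with fresh randomness. The following bounds hold conditionally on any outcome of Step 1.

Let $J$ be the least integer with $2^J\ge44/\alpha'$. For each child and each $1\le i\le J$, fix a $(t,2^{-i})$-estimator. Let $Z_j^{(i)}$ be the result of substituting its estimates into $Z_j$, and put $Z_j^{(0)}=0$. By Minkowski's inequality,
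$$\|Z_j^{(i)}-Z_j\|_p\le2^{-i}\qquad\text{for }0\le i\le J.$$

A *trial at level $i$* picks $j$ uniformly at random, runs the required estimators on $u_j$ afresh, and returns $D_i=Z_j^{(i)}-Z_j^{(i-1)}$. Thus $\|D_i\|_p\le3\cdot2^{-i}$. For each $1\le i\le J$, average $n_i=p\,8^{J-i}$ independent trials. Our estimate of $\bar Z$ is the sum of these $J$ averages.

The expectations telescope, so the bias is at most $2^{-J}$. By symmetrization and Khintchine's inequality, the average of $n_i$ independent copies of $D_i$ deviates from its mean, in $\|\cdot\|_p$, by at most
$$2\sqrt{p/n_i}\;\|D_i\|_p\le6\cdot2^{-J}\,2^{-(J-i)/2}.$$
Summing over $i$ and adding the bias gives an error of at most $22\cdot2^{-J}\le\alpha'/2$. Together with Step 1, this is the required accuracy.

**Cost.** In both steps, the nodes read depend only on the random bits. Step 2 costs at most
$$\sum_{i=1}^J2p\,8^{J-i}\,16^i\,K(h-1,t)\le4p\,16^J\,K(h-1,t).$$
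Since $16^J=O(\alpha^{-4})$, the total cost is at most
$$\Big(1+M^{C_1}K(h-1,t-1)+C_2\,p\,K(h-1,t)\Big)\,\alpha^{-4}$$
for absolute constants $C_1,C_2$ that do not depend on $C$. This is at most $K(h,t)\alpha^{-4}$ once $C\ge\max\{C_1,C_2+2\}$. ∎

*Proof of Theorem 2.2.* Run a $(T,M^{-3})$-estimator at the root, and estimate $F_y(x)$ by
$$\mathrm{ed}(x,r)+W\cdot\hat A^T_{\mathrm{root}}(0,|x|).$$
By Lemma 5.3, Markov's inequality and $W\le ML$, with probability at least $3/4$ the error is at most
$$\frac{2\,\mathrm{ed}(x,r)+23W}{M^3}\le\frac{L+\mathrm{ed}(x,r)}{2M}.$$
Take the median of $O(\log(2|X|))$ independent runs. For each $y\in\mathcal Y$, the bound then holds for all $x\in X$ simultaneously with probability at least $1/2$. By averaging, some fixing of the random bits succeeds for at least half of $\mathcal Y$.

This fixing determines which nodes are read. Two successful templates with the same labels at those nodes would receive the same estimates, and so would not be separated. Hence the successful templates have distinct label sequences, and
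$$\ln|\mathcal Y|\le\ln2+O(\log(2|X|))\cdot M^{12}K(H,T)\cdot O(M\log m+\log|\mathcal G|).$$

Finally, $M=\Theta(\log^{1/40}m)$, so $p=O(\log\log m)$ and $H=O(\log m/\log\log m)$. Therefore
$$\ln K(H,T)=H\ln(Cp)+CM^{39}\ln M=O\Big(\frac{\log m\,\log\log\log m}{\log\log m}\Big),$$
which gives the stated bound on $\Gamma_0$. ∎

## References

- [ACC+26] S. R. Azgor, D. Chakraborty, L. V. Cuong, D. Das, M. Habib, T. L. Nguyen. Ulam rank aggregation is hard to approximate for four rankings. arXiv:2609.05874, 2026.
- [AKK99] S. Arora, D. Karger, M. Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. *J. Comput. Syst. Sci.*, 1999.
- [AKO10] A. Andoni, R. Krauthgamer, K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. *FOCS*, 2010.
- [ALM+98] S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM*, 1998.
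- [BD01] P. Bonizzoni, G. Della Vedova. The complexity of multiple sequence alignment with SP-score that is a metric. *Theor. Comput. Sci.*, 2001.
- [BLP97] V. Bafna, E. Lawler, P. Pevzner. Approximation algorithms for multiple sequence alignment. *Theor. Comput. Sci.*, 1997.
- [CDK21] D. Chakraborty, D. Das, R. Krauthgamer. Approximating the median under the Ulam metric. *SODA*, 2021.
- [CDK23] D. Chakraborty, D. Das, R. Krauthgamer. Clustering permutations: New techniques with streaming applications. *ITCS*, 2023.
- [Eli06] I. Elias. Settling the intractability of multiple alignment. *J. Comput. Biol.*, 2006.
- [Gil08] M. Giles. Multilevel Monte Carlo path simulation. *Oper. Res.*, 2008.
- [Gus93] D. Gusfield. Efficient methods for multiple sequence alignment with guaranteed error bounds. *Bull. Math. Biol.*, 1993.
- [HC00] C. de la Higuera, F. Casacuberta. Topology of strings: Median string is NP-complete. *Theor. Comput. Sci.*, 2000.
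- [IP01] R. Impagliazzo, R. Paturi. On the complexity of $k$-SAT. *J. Comput. Syst. Sci.*, 2001.
- [JD04] W. Just, G. Della Vedova. Multiple sequence alignment as a facility-location problem. *INFORMS J. Comput.*, 2004.
- [JKL99] T. Jiang, P. Kearney, M. Li. Some open problems in computational molecular biology. *SIGACT News*, 1999.
- [Jus01] W. Just. Computational complexity of multiple sequence alignment with SP-score. *J. Comput. Biol.*, 2001.
- [Mat00] J. Matoušek. On approximate geometric $k$-clustering. *Discrete Comput. Geom.*, 2000.
- [MR26] X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.
- [MWL07] B. Ma, L. Wang, M. Li. Near optimal multiple alignment within a band in polynomial time. *J. Comput. Syst. Sci.*, 2007.
- [NR03] F. Nicolas, E. Rivals. Complexities of the centre and median string problems. *CPM*, 2003.
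- [Ope26] OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, 2026.
- [Pev92] P. Pevzner. Multiple alignment, communication cost, and graph matching. *SIAM J. Appl. Math.*, 1992.
- [RS13] A. Rakhlin, K. Sridharan. Online learning with predictable sequences. *COLT*, 2013.
- [SL14] J. Steinhardt, P. Liang. Adaptivity and optimism: An improved exponentiated gradient algorithm. *ICML*, 2014.
- [WJ94] L. Wang, T. Jiang. On the complexity of multiple sequence alignment. *J. Comput. Biol.*, 1994.
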